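\documentclass[12pt]{amsart}
\usepackage[a4paper,hmargin=2.6cm,vmargin=3cm]{geometry}
\usepackage{amssymb,mathtools,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\MM}{\mathbb M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cI}{\mathcal I}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\bH}{\mathbf H}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sG}{\mathsf G}
\newcommand{\sC}{\mathsf C}
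\newcommand{\sK}{\mathsf K}
\newcommand{\sE}{\mathsf E}
\newcommand{\sS}{\mathsf S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fF}{\mathfrak F}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Outliers in the forbidden region]{Outliers in the forbidden region of the Gaussian entire function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When the Gaussian entire function is conditioned to have no zeros in a large domain, its zeros also retreat from a surrounding \emph{forbidden region}. We determine the point process formed by the zeros that stay behind, for all analytic holes that are strictly disk-like in the sense of Nishry and Wennman.

The limit depends only on the conformal type of the forbidden region and on one phase, which turns with the size of the hole. It is a mixture of zero sets of Gaussian Laurent series on an annulus. The mixing law is a Gaussian divided by a theta function, and it is a point mass only if the hole is a disk. We also find the probability of such a non-circular hole up to a factor $1+o(1)$.
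\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Random zeros on the hole event}
Let $(\xi_k)$ be independent standard complex Gaussians, and let $r$ be large. The zeros of the Gaussian entire function
\[
F(z)=\sum_{k\ge0}\xi_ka_kz^k,\qquad a_k=\frac{r^k}{\sqrt{k!}},
\]
form a translation invariant point process of intensity $r^2/\pi$. Given a Jordan domain $G$, the \emph{hole event} $\cH_r$ is the event that $F$ has no zeros in $\overline G$.

Ghosh and Nishry \cite{GN} discovered that, for $G=\D$, the conditional density of zeros vanishes to leading order in the whole annulus $1<|z|<\sqrt e$. Nishry and Wennman \cite{NW} showed that every smooth hole is surrounded by such a gap, and characterized the holes for which its outer boundary is a circle. We consider the non-degenerate analytic members of their class.

\begin{defn}[Admissible hole]
Let $G\ni0$ be a Jordan domain with real-analytic boundary, scaled so that there is a conformal map $\varphi:G\to\D$ with $\varphi(0)=0$ and $\varphi'(0)=1$. Put $h(z)=z/\varphi(z)$. We call $G$ \emph{admissible} if, for some $c>0$,
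\begin{equation}\label{eq:adm}
\log|h(z)|\le\Big(\frac1{2e}-c\Big)|z|^2,\qquad z\in\overline G .
\end{equation}
\end{defn}

With $c=0$, this is the \emph{disk-like} condition of \cite{NW}. By the maximum principle, $G$ is admissible whenever $\varphi''(0)=0$ and $|\log h|<|z|^2/(2e)$ on $\partial G$. Examples are ellipses of small eccentricity, and the images of $\D$ under $\zeta+\eps\zeta^k$ for $k\ge3$ and small $\eps$.

An admissible hole satisfies $\overline G\subset\D(0,\sqrt e)$. By \cite[Theorems 1.4 and 1.6]{NW}, conditionally on $\cH_r$,
\begin{equation}\label{eq:NW}
\frac1{r^2}\sum_{F(z)=0}\delta_z\longrightarrow e\,\omega+\frac1\pi 1_{\{|z|>\sqrt e\}}\,dA
\end{equation}
vaguely in probability, where $\omega$ is the harmonic measure of $G$ at $0$. We refer to
\[
\Omega=\D(0,\sqrt e)\setminus\overline G
\]
as the \emph{forbidden region}, and to the zeros in $\Omega$ as \emph{outliers}. The limit \eqref{eq:NW} says only that a compact part of $\Omega$ holds $o(r^2)$ outliers. We ask how many there really are, and how they are distributed.

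\subsection{The outlier process}
Let $\Phi_r$ be the zero set of $F$ in $\Omega$ under $\Pp(\,\cdot\mid\cH_r)$. Convergence in law of $\Phi_r$ will mean convergence in distribution of the unnormalized sums $\sum_{z\in\Phi_r}\phi(z)$, for all $\phi\in C_c(\Omega)$.

Two numbers attached to $G$ enter the answer. The first is the modulus $T$ of the forbidden region, defined by the existence of a conformal map
\[
\chi:\Omega\to\{1<|u|<e^{T/2}\},\qquad \chi(\partial G)=\T .
\]
We will see that $T\le1$, with equality only for the disk. The second is $\varrho=|\kappa|^2$, where $\log h(z)=\kappa z^2/(2e)+O(z^3)$. By \eqref{eq:adm} we have $\varrho<1$. Put
\[
\Lambda_r=\log\big(2\pi(1-\varrho)r^2\big),\qquad
y_r=\frac{\Lambda_r+1}{2}-er^2-\frac{\varrho}{1-\varrho}.
\]

For $x\in\R$, consider the Gaussian Laurent series
\[
L_x(u)=\sum_{j\in\Z}\frac{\xi_j\,u^j}{\sqrt{1+e^{T(j+x)}}},\qquad 1<|u|<e^{T/2}.
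\]
The law of its zero set depends only on $x$ modulo $1$. Up to the inversion $u\mapsto1/u$, this is the permanental-determinantal process of Katori and Shirai \cite{KS}, whose correlation functions are known explicitly.

Finally, let $Z$ be a standard real Gaussian, and set
\[
\Theta(x)=\sum_{m\in\Z+\frac12}e^{-T(x-m)^2/2},\qquad
x_y=y+\sqrt{\frac{1-T}{T}}\,Z,\qquad
\cM(y)=\E\,\frac1{\Theta(x_y)} .
\]
We denote by $\pi_y$ the probability measure $\pi_y(B)=\cM(y)^{-1}\,\E\big[1_B(x_y)/\Theta(x_y)\big]$.

\begin{thm}[Outliers in the forbidden region]\label{thm:out}
Suppose that $G$ is admissible, and let $r\to\infty$ along a sequence for which $y_r\to y$ in $\R/\Z$. Then $\Phi_r$ converges in law to the zero set of $L_x\circ\chi$, where $x$ has law $\pi_y$ and is independent of the coefficients $(\xi_j)_{j\in\Z}$.
\end{thm}

In particular, the number of outliers in a compact subset of $\Omega$ is tight, and it does not tend to zero if the set has interior points. For the disk, $\pi_y=\delta_y$ and a single Katori--Shirai process appears. For every other admissible hole, the parameter $x$ remains random in the limit.

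\subsection{The hole probability}
The normalizing factor $\cM$ also shows up in the probability of the hole.

\begin{thm}[Probability of a non-circular hole]\label{thm:prob}
For every admissible $G$ there is a constant $c_G\in\R$ such that, as $r\to\infty$,
\[
\log\Pp(\cH_r)=-\frac{e^2}{4}r^4+\frac e2r^2\Lambda_r-\frac{\Lambda_r^2}{8}
+\Big(\frac{\varrho}{1-\varrho}-\frac16\Big)\log r+c_G+\log\cM(y_r)+o(1).
\]
\end{thm}

It was observed in \cite{NW} that the leading term is the same for all disk-like holes. Theorem~\ref{thm:prob} shows that the shape is first felt at order $r^2$, and that all unbounded terms depend on it only through $|\varphi'''(0)|$.

\subsection{Description of the approach}
The guiding idea is taken from the work of Butez, Garc\'ia-Zelada, Nishry and Wennman \cite{BGNW} on weakly confined Coulomb gases. In an uncharged region, one divides by the holomorphic function which carries the macroscopic charge. What remains is a Hilbert space of holomorphic functions on that region. Its weight can be removed by a zero-free multiplier, except for one parameter in $\R/\Z$ for each bounded complementary component.

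The conditioned function $F$ is not Gaussian and its zeros are not determinantal, so there is at first no Hilbert space to which this idea applies. We produce one by conditioning further. For an integer $n$ close to $er^2$, write
\[
F=F(0)\,h^ne^{g\circ\varphi}\quad\text{in }G,\qquad F=z^nY\quad\text{in }\Omega .
\]
We show that $g$ and $Y$ are tight, and that \emph{given $g$}, the limit of $Y$ is the Gaussian function of a Hardy space on $\Omega$ with the weight $e^{-2\Re g\circ\varphi}$ on $\partial G$. Removing this random weight leaves a random parameter, which is the $x$ of Theorem~\ref{thm:out}.

The Gaussian structure comes from the Schur recursion, which provides volume preserving coordinates on the set of zero-free polynomials (Section~\ref{s:back}). Tightness is proved in Section~\ref{s:tight}. There we remove the tail of the Taylor series without moving the zeros near the hole, and dominate the resulting polynomial by a weakly confined Coulomb gas. In Section~\ref{s:limit} we pass to the limit and evaluate the Gaussian integral over $Y$.

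\subsection{Remarks and related work}
\subsubsection{Previous work}
For the disk, Sodin and Tsirelson \cite{ST} showed that $-\log\Pp(\cH_r)\asymp r^4$, and Nishry \cite{Ni} found the constant $e^2/4$. The results of \cite{GN,NW} rest on the large deviation functional of Zeitouni and Zelditch \cite{ZZ}; see Du \cite{Du} for a recent extension to power-exponential weights. For the disk, \cite{GN} bounds the expected number of outliers in a compact part of $\Omega$ by $O(r^{1+\eps})$. We use \eqref{eq:NW} as the starting point of our estimates.

The Schur recursion is classical \cite{Si}, and its Jacobian appears in \cite{Fam,KK}. Our reference ensemble is the truncated unitary ensemble of \cite{ZS}, whose connection with Gaussian analytic functions was found by Krishnapur \cite{Kr}. Coulomb gases in a Jordan domain were analyzed by means of Faber polynomials in \cite{SY}, and of the Grunsky operator in \cite{JV}. Both devices are used below. The determinant computation of Section~\ref{ss:gauge} follows the formalism of Segal and Wilson \cite{SW}.

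\subsubsection{Further questions}
We do not treat holes with corners, or holes whose forbidden region is bounded by a quadrature domain with several nodes. We also do not give a rate of convergence or a closed formula for $c_G$.

\subsection{Notation}
We write $dA$ for area measure and $\D_t=\D(0,t)$. The constants $c,C>0$ may depend on $G$ and on the radii fixed below, but not on $r$. For a Laurent series $p$, we put $p^\#(\zeta)=\overline{p(1/\bar\zeta)}$. The operators $P_+$ and $P_-$ retain the positive and the non-positive powers, respectively, and $Y_\pm=P_\pm Y$. For a fixed $R>1$, we use the Banach algebra
\[
W=\Big\{p=\sum_{j\in\Z}p_j\zeta^j:\ \|p\|=\sum_j|p_j|R^j<\infty\Big\},\qquad W_\pm=P_\pm W .
\]
The $L^2$-norm on $\T$ for normalized arc length is $\|\cdot\|_2$, and $\|\cdot\|_{\rm out}$ is the corresponding norm on the circle $|z|=\sqrt e$.

\section{Background on zero-free polynomials}\label{s:back}

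\subsection{Removing the dominant factor}
Throughout, $n>2r^2$ is any integer with $|\log a_n|\le2$. By Stirling's formula,
\begin{equation}\label{eq:d}
d:=n-er^2+\tfrac12\log(2\pi er^2)=\log a_n^{-2}+o(1).
\end{equation}
Put $\rho=\sqrt n/r$, so that $\rho\to\sqrt e$. Since $a_k^2/a_{k-1}^2=r^2/k$, we have
\begin{equation}\label{eq:ak}
a_k\rho^k\le a_n\rho^n,\qquad \frac{a_{n+j}}{a_n}\to e^{-j/2},\qquad
\prod_{j=1}^Ma_{n+j}^{-2}\le C^M\rho^{M^2}e^{M^3/n}.
\end{equation}

The map $\psi=\varphi^{-1}$ is univalent near $\overline{\D}_{R_*}$ for some $R_*>1$, which we choose so that $\psi(\overline\D_{R_*})\subset\D_{\sqrt e}$. Fix $\delta<1$ with $\overline\D_\delta\subset\psi(\D_{1/2})$. Then fix $R>1$, as close to $1$ as we please, such that $R^3<\min(R_*,2)$ and
\begin{equation}\label{eq:strict}
R\,|h(z)|\,e^{-|z|^2/(2e)}\le1-c\qquad\text{on }\psi(\overline\D_R)\setminus\D_\delta .
\end{equation}
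This is possible by \eqref{eq:adm}.

The functions $a_kz^k$ are orthonormal with respect to $d\gamma=\pi^{-1}r^2e^{-r^2|z|^2}dA$. Define
\[
\cN=\int_{\D_\delta}|h|^{2n}d\gamma,\qquad d\nu=\cN^{-1}1_{\D_\delta}|h|^{2n}d\gamma,\qquad
\fa=-\tfrac12\log(1-\varrho),\qquad\fb=\frac{\varrho}{1-\varrho}.
\]

\begin{lem}\label{lem:laplace}
We have $(n+1)\log\cN=\fa n+\fb(n-er^2)+{\rm const}+o(1)$. If $g=\sum_{k\ge1}g_k\zeta^k$ is bounded by $K$ on $\D_{3/4}$, then $|\int g\circ\varphi\,d\nu|\le CK/n$. Uniformly for bounded $K$,
\[
\int|e^{g\circ\varphi}|^2d\nu=1+\frac{\cI(g)+o(1)}n ,
\]
where $\cI$ is the sum of a real-linear form in $(g_1,g_2)$ and a non-negative quadratic form in $g_1$.
\end{lem}

\begin{proof}
Write $n=er^2(1+\epsilon)$, so that $\epsilon=O(r^{-2}\log r)$. In the variable $u=rz$, the measure $|h|^{2n}d\gamma$ has density
\[
\pi^{-1}\exp\big(-|u|^2+(1+\epsilon)\Re(\kappa u^2)+O(|u|^3/r)\big),
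\]
which is at most $e^{-c|u|^2}$ by \eqref{eq:adm}. Expand in powers of $1/r$. The first correction is odd in $u$, so
\[
\log\cN=-\tfrac12\log\big(1-\varrho(1+\epsilon)^2\big)+{\rm const}\cdot r^{-2}+o(r^{-2}).
\]
The same expansion shows that the $\nu$-integrals of $nz$, $nz^2$ and $n|z|^2$ converge, while that of $n|z|^3$ tends to zero. It remains to use $g\circ\varphi=g_1z+g_2z^2+O(Kz^3)$. The quadratic part of $\cI$ is $\lim2n\int(\Re g_1z)^2d\nu$.
\end{proof}

We will work with the functions
\[
Y_r=\sqrt{\cN}\,z^{-n}F,\qquad f=\sqrt{\cN}\,(F/h^n)\circ\psi=\zeta^n\,Y_r\circ\psi .
\]
The hole event says that $f$ has no zeros in $\overline\D$. The Taylor coefficients of $f$ are triangular linear functions of $(\xi_k)$, with diagonal entries $\sqrt\cN a_k$. We also put
\[
\lambda_r=\frac1{\cN a_n^2},\qquad \cZ_r=\cN^{-(n+1)}\prod_{k=0}^na_k^{-2},\qquad
\MM_r=\frac{\Pp(\,\cdot\,\cap\cH_r)}{\cZ_r}.
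\]
Note that $\lambda_r$ stays in a compact subset of $(0,\infty)$.

\subsection{Schur coordinates}
Let $\cP_k$ be the set of polynomials of degree at most $k$ with no zeros in $\overline\D$. We equip it with Lebesgue measure on the coefficients. For $p_{k-1}\in\cP_{k-1}$ and $t_k\in\C$, define
\begin{equation}\label{eq:schur}
p_k=\frac{p_{k-1}+\alpha_k\zeta^kp_{k-1}^\#}{\sqrt{1-|\alpha_k|^2}},\qquad
\alpha_k=\frac{t_k/\overline{p_{k-1}(0)}}{\sqrt{1+|t_k/p_{k-1}(0)|^2}} .
\end{equation}
The coefficient of $\zeta^k$ in $p_k$ is $t_k$. Moreover, $p_k(0)$ has the same argument as $p_{k-1}(0)$, and
\[
|p_k(0)|^2=|p_{k-1}(0)|^2+|t_k|^2,\qquad \alpha_k=t_k/\overline{p_k(0)} .
\]

\begin{lem}\label{lem:schur}
The map $(p_{k-1},t_k)\mapsto p_k$ is a volume preserving bijection of $\cP_{k-1}\times\C$ onto $\cP_k$.
\end{lem}

\begin{proof}
Since $|p^\#|=|p|$ on $\T$, Rouch\'e's theorem gives $p_k\in\cP_k$. Conversely, the top coefficient of any $p_k\in\cP_k$ is smaller in modulus than $p_k(0)$. This determines $\alpha_k\in\D$, and the inverse map is $p_{k-1}=(1-|\alpha_k|^2)^{-1/2}(p_k-\alpha_k\zeta^kp_k^\#)$.

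For fixed $t_k$, the map $p_{k-1}(0)\mapsto p_k(0)$ preserves area. Once these two numbers are fixed, the other $k-1$ coefficients are transformed by $(1-|\alpha_k|^2)^{-1/2}(I+|\alpha_k|J)$, where $J$ is an antilinear involution. The eigenvalues $\pm1$ of $J$ have equal multiplicity, so the determinant is $1$.
\end{proof}

Thus each $p\in\cP_N$ has \emph{Schur truncations} $p_m\in\cP_m$, $m\le N$, and coordinates $t_0=p_0,t_1,\dots,t_N$ with $|p(0)|^2=\sum|t_k|^2$. To $p_m$ we attach
\[
w_{p_m}=p_m^\#/\overline{p_m(0)},\qquad H_{p_m}=\zeta^{-m}p_m/w_{p_m}.
\]
The functions $w_{p_m}^{\pm1}$ and $H_{p_m}$ belong to $W_-$. Since $|H_{p_m}|=|p_m(0)|$ on $\T$, we have $\|H_{p_m}\|\le C|p_m(0)|$.

\subsection{The effect of the last coordinates}
Fix $p_m$, and regard $p=p_N$ as a function of $\tau=\sum_{j=1}^{N-m}t_{m+j}\zeta^j$. Put
\[
\bH(\tau)=\zeta^{-m}p/w_{p_m},\qquad \eta_m=\|\tau\|/|p_m(0)| .
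\]
It is important that the constants in the next lemma do not depend on $m$, $N$ or $p_m$. Derivatives and Jacobians are taken in the real sense.

\begin{lem}[Linearization]\label{lem:lin}
There is $\eta_*>0$ such that, if $\eta_m\le\eta_*$, then
\begin{enumerate}[label=(\roman*)]
\item $p/p_m=1+O(\eta_m)$ on $\overline\D$;
\item $\|\bH(\tau)-H_{p_m}-\tau\|\le C\eta_m\|\tau\|$ and $\|D\bH(\tau)-I\|\le C\eta_m$;
\item the Jacobian of $\tau\mapsto P_+\bH(\tau)$ is $1+O(\eta_m)$.
\end{enumerate}
Furthermore, for any $p\in\cP_N$ and $n\le N$,
\begin{enumerate}[label=(\roman*),resume]
\item if $\epsilon=\|\zeta^{-n}p/p^\#\|$ is small enough, then $\eta_n\le C\epsilon$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $u_k=t_k/\overline{p_m(0)}$. Then $\alpha_k=u_k(1+\sum_{m<i\le k}|u_i|^2)^{-1/2}$. Iterating \eqref{eq:schur}, we find that $p=Ap_m+\zeta^mBp_m^\#$, where $A$ and $\zeta^mB$ collect the terms with even and odd $l$, respectively, in
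\[
\Big(1+\sum_{k>m}|u_k|^2\Big)^{1/2}\sum_{l\ge0}\ \sum_{k_1>\dots>k_l>m}
\alpha_{k_1}\bar\alpha_{k_2}\alpha_{k_3}\cdots\,\zeta^{k_1-k_2+k_3-\cdots}.
\]
For $l\ge1$, the corresponding monomial of $A$ or $B$ has degree between $1$ and $k_1-m$. Hence the $l$-th term is a real $l$-linear map of norm at most $1$ in the variable $\sum_j\alpha_{m+j}\zeta^j\in W$. With $u=\tau/\overline{p_m(0)}$, it follows that $A-1$ and $B-u$ are $O(\eta_m^2)$ in $W$, and that their derivatives in $u$ are $O(\eta_m)$. This gives (i) on $\T$, and hence on $\overline\D$. It also gives (ii), because $\bH=AH_{p_m}+\overline{p_m(0)}B$.

For (iii), let $\Delta_k$ be the Jacobian of the map which takes $(t_k,\dots,t_N)$ to the coefficients of $p$ of index $k,\dots,N$, the earlier coordinates being fixed. Division by $w_{p_{k-1}}$ adds to each coefficient a combination of those of higher index. It therefore changes neither $\Delta_k$ nor its minor $\Delta_{k+1}$. By (ii) at level $k-1$, the Jacobian matrix becomes $I+O(\eta_{k-1})$ in operator norm after this division. Thus $\Delta_k/\Delta_{k+1}$ is the determinant of a real $2\times2$ Schur complement of the form $I+O(\eta_{k-1})$. Since $\eta_k\le R^{m-k}\eta_m$, multiplying over $k>m$ proves (iii).

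We prove (iv) by downward induction, starting from $\eta_N=0$. Suppose that $m\ge n$ and $\eta_m\le\eta_*$. We have
\[
\bH(\tau)/\overline{p_m(0)}=(\zeta^{-m}p/p^\#)\,(p/p_m)^\# .
\]
The first factor has norm at most $\epsilon$, and the second has bounded norm by (i). The constant term of $H_{p_m}$ is $t_m$, so (ii) yields $|\alpha_m|+\eta_m\le C\epsilon+C\eta_m^2$. If $\eta_*$ is small, this gives $|\alpha_m|+\eta_m\le C\epsilon$. Then
\[
\eta_{m-1}=R\,(|\alpha_m|+\eta_m)(1-|\alpha_m|^2)^{-1/2}\le\eta_*,
\]
and the induction continues.
\end{proof}

\subsection{The reference ensemble}
By Lemma~\ref{lem:schur}, $\pi^{-n-1}e^{-|p(0)|^2}$ is a probability density on $\cP_n$, under which $t_0,\dots,t_n$ are independent standard complex Gaussians. We call it the \emph{reference law}.

\begin{lem}\label{lem:ref}
Under the reference law, $(\log(p/p(0)),H_p)$ converges in law in ${\rm Hol}(\D)\times W_-$, as $n\to\infty$, to a pair of independent series
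\begin{equation}\label{eq:gH}
g=\sum_{k\ge1}\frac{\xi'_k}{\sqrt k}\zeta^k,\qquad H=\sum_{j\le0}\xi''_j\zeta^j
\end{equation}
with independent standard complex Gaussian coefficients $\xi'_k$ and $\xi''_j$.
\end{lem}

\begin{proof}
Write $p=p(0)\prod_i(1-\zeta x_i)$. The variable $|p(0)|^2$ has the Gamma law with parameter $n+1$. Independently of it, the $x_i$ have density proportional to $\prod_{i<j}|x_i-x_j|^2$ on $\D^n$. The Schur polynomials $s_\mu(x)$ are therefore orthogonal, with
\[
\E|s_\mu|^2=\prod_{i=1}^n\frac{n-i+1}{\mu_i+n-i+1}.
\]
This is at most $1$, and tends to $1$ for fixed $\mu$. As in \cite{DS}, the mixed moments of the power sums $\sum_ix_i^k$ thus converge to those of independent complex Gaussians of variance $k$. Their second moments are at most $k$, since a power sum is a signed sum of $k$ hook polynomials. This proves the convergence of $\log(p/p(0))$.

Taking $\mu=(1^{n-j})$, we see that the coefficient of $\zeta^{n-j}$ in $p$ has second moment $j+1$. Hence $H_p$ is tight in $W_-$. Now fix $J$ and apply Lemma~\ref{lem:lin} with $m=n-J$. Since $\eta_m\to0$ in probability, $\log(p/p_m)\to0$, and the top $J$ coefficients of $H_p$ are $t_n,\dots,t_{m+1}$ up to errors which tend to zero. These variables are independent of $p_m$.
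\end{proof}

\section{Tightness on the hole event}\label{s:tight}

Fix $R_1<R_2<R_3<R_4<\sqrt e$ with $\psi(\overline\D_{R_*})\subset\D_{R_1}$. On $\cH_r$ we put $g=\log(f/f(0))$ and $X=\max(1,X_1,X_2,X_3,X_4)$, where
\begin{align*}
X_1&=\max_{|\zeta|=R^{1/4}}\log|Y_r(\psi(\zeta))|,&
X_2&=-\frac1{2\pi}\int_0^{2\pi}\log|Y_r(R_1e^{i\theta})|\,d\theta,\\
X_3&=\max_{|\zeta|=R^{-1/4}}\Re g(\zeta),&
X_4&=\sup_{j\ge1}\log\big(|\xi_{n+j}|/j\big).
\end{align*}
The goal of this section is the following result.

\begin{prop}[Tightness]\label{prop:tight}
The total mass of $\MM_r$ is bounded as $r\to\infty$. The events
$\cE_K=\{X\le K,\ \big||f(0)|^2/n-1\big|\le n^{-1/4}\}$ satisfy
\[
\lim_{K\to\infty}\limsup_{r\to\infty}\MM_r(\cE_K^c)=0 .
\]
\end{prop}

\subsection{Removing the tail}
We first record what a bound on $X$ implies.

\begin{lem}\label{lem:conseq}
Suppose that $\cH_r$ occurs and that $X\le K$.
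\begin{enumerate}[label=(\roman*)]
\item We have $|g|\le CK$ on $\D_{R^{-1/2}}$, $|Y_{r,+}|\le Ce^K$ on $\D_{R_4}$, and $|Y_r|\le Ce^K$ on $\Omega'=\D_{R_4}\setminus\psi(\overline\D_{R^{1/4}})$.
\item There is a radius $R_0\in[R_2,R_3]$, taken from a deterministic set of at most $e^{CK}$ values, such that $|Y_r|\ge e^{-CK}$ on $|z|=R_0$.
\item Let $z_1,\dots,z_k$ be the zeros of $F$ in $\D_{R_0}$, and put $P=\prod_i(z-z_i)$. Then $|k-n|\le CK$. Moreover, $\log|P/z^k|$ is at most $CK$ for $|z|\ge R_0$, and at least $-CK$ for $|z|\ge R_4$.
\end{enumerate}
\end{lem}

\begin{proof}
The bound on $g$ is the Borel--Carath\'eodory inequality, and the bound on $Y_{r,+}$ follows from \eqref{eq:ak}. The function $Y_{r,-}$ is holomorphic outside $\psi(\overline\D_{R^{1/4}})$, including at $\infty$. The maximum principle thus completes (i).

The subharmonic function $K^{-1}\log|Y_r|$ is bounded above on $\Omega'$, and is at least $-1$ at some point of the circle $|z|=R_1$. Such functions form a precompact family in $L^1_{\rm loc}(\Omega')$, see \cite[\S3.2]{Ho}. Consequently, on each compact subset of $\Omega'$, the $L^1$-norm of $\log|Y_r|$ and the number of zeros of $F$ are both $O(K)$.

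Near the annulus $R_2\le|z|\le R_3$, we may therefore write $\log|Y_r|$ as a sum of $O(K)$ terms $\log|z-z'|$ and a harmonic function of size $O(K)$. Use $|z-z'|\ge\big||z|-|z'|\big|$ and average over the radius. This gives a circle on which $|Y_r|\ge e^{-CK}$. Since $|Y_r'|\le Ce^K$ on the annulus, the radius may be moved to a grid of mesh $e^{-CK}$. This is (ii).

Let $\chi_0$ be a cut-off function which equals $1$ on $\D_{R_1}$ and is supported in $\D_{R_2}$. If $v$ is harmonic on $\D_{R_2}$, then
\[
\sum_{F(z')=0}(\chi_0v)(z')-nv(0)=\frac1{2\pi}\int\Delta(\chi_0v)\log|Y_r|\,dA .
\]
Apply this with $v=1$, and with $v(z')=\log|1-z'/z|$ where $|z|\ge R_0$. The right-hand side is $O(K)$, and only $O(K)$ of the $z_i$ lie outside $\D_{R_1}$. This gives the first two claims of (iii). The function $\log|P/z^k|$ is harmonic for $|z|>R_0$ and vanishes at $\infty$, so the last claim follows from Harnack's inequality.
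\end{proof}

Write $b_k=\xi_ka_k$, and let $F_m$ be the Taylor polynomial of $F$ of degree $m$. It need not be zero-free in $G$, even when $F$ is. The next lemma repairs this at a small cost.

\begin{lem}[Polynomial replacement]\label{lem:repl}
There is a constant $C_0$ such that the following holds for $1\le K\le n/C_0$, with $M=\lceil C_0K\rceil$ and $m=n+M$. Fix $b_0$ and $(b_k)_{k>m}$. Up to a null set, the set of $(b_1,\dots,b_m)$ for which $\cH_r$ occurs and $X\le K$ splits into at most $e^{CK}$ pieces. On each piece there is an injective map $F\mapsto\widetilde F$, with Jacobian between $1/C$ and $C$, into the polynomials of degree at most $m$ with constant term $b_0$. It satisfies
\[
|\widetilde F/F-1|\le\tfrac12\ \text{ on }\D_{R_2},\qquad
|\widetilde F-F_m|\le\rho^n\ \text{ on }|z|=\rho .
\]
In addition, $|F-F_m|\le1$ on $\D_\delta$.
\end{lem}

\begin{proof}
We split according to the value of $R_0$, and use the notation of Lemma~\ref{lem:conseq}. If $C_0$ is large, then $1\le k\le m$. By \eqref{eq:ak}, we have $|F-F_m|\le Ce^{K-cM}|z|^n$ on $\overline\D_{R_4}$, which proves the last claim. Define
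\[
\mathcal C(z)=\frac1{2\pi i}\int_{|u|=R_4}\frac{F(u)-F_m(u)}{P(u)}\Big(\frac1{u-z}-\frac1u\Big)du .
\]
By Lemma~\ref{lem:conseq}(iii), $|\mathcal C|\le e^{CK-cM}$ on $\overline\D_{R_3}$ and for $|z|\ge\rho$. By the jump formula, the function
\[
\widetilde F=F-P\mathcal C\quad(|z|<R_4),\qquad \widetilde F=F_m-P\mathcal C\quad(|z|>R_4)
\]
is entire. Hence $\widetilde F-F_m$ is a polynomial of degree at most $k$ which vanishes at $0$, and it is bounded by $e^{CK-cM}\rho^n$ on $|z|=\rho$.

We have $|F/P|\ge e^{-CK}$ on $|z|=R_0$, and therefore throughout $\overline\D_{R_0}$. It follows that $\widetilde F=Fe^{\epsilon}$ on this disk, where $\epsilon$ is holomorphic, $\epsilon(0)=0$ and $|\epsilon|\le e^{CK-cM}$. Taking $C_0$ large gives the stated estimates.

Off a null set, the $z_i$ are distinct. They are also the zeros of $\widetilde F$ in $\D_{R_0}$. Together with $b_0$ and $(b_j)_{j>k}$ they determine $b_1,\dots,b_k$, so the map is injective. Use $(z_1,\dots,z_k,b_{k+1},\dots,b_m)$ as local coordinates for both $F$ and $\widetilde F$. Differentiating the equations $F(z_i)=0$ and $\widetilde F(z_i)=0$, we find that the Jacobian of the map is
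\[
\prod_i|\widetilde F'(z_i)/F'(z_i)|^2=\exp\Big(2\Re\sum_i\epsilon(z_i)\Big).
\]
Finally, $F'/F=n/z+Y_r'/Y_r$ and $\epsilon(0)=0$, so that
\[
\sum_i\epsilon(z_i)=\frac1{2\pi i}\int_{|z|=R_0}\epsilon\,\frac{Y_r'}{Y_r}\,dz=O(e^{CK-cM})=O(1).\qedhere
\]
\end{proof}

\subsection{Comparison with a Coulomb gas}
The reciprocals of the zeros of $\widetilde F$ lie in the closed Jordan domain $E=\{1/z:z\notin G\}\cup\{0\}$. We will use the following test functions $v$ on $E$, each with two associated numbers $\sigma$ and $\bar v$:
\begin{enumerate}[label=(\arabic*)]
\item $v(x)=\log|1-zx|$, $\sigma=1$, $\bar v=\log|z|$, where $R^{1/8}\le|\varphi(z)|\le R^{1/2}$;
\item $v(x)=-\log\max(1,R_1|x|)$, $\sigma=-1$, $\bar v=-\log R_1$;
\item $v(x)=\log|1-zx|$, $\sigma=0$, $\bar v=\log|h(z)|$, where $R^{-1/2}\le|\varphi(z)|\le R^{-1/8}$.
\end{enumerate}
The next estimate is proved in Appendix~\ref{app:gram}.

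\begin{lem}\label{lem:gram}
For these functions, for $M\ge1$ and $0\le t\le cn$, and with $m=n+M$,
\[
\frac1{m!}\int_{E^m}\prod_{i<j}|x_i-x_j|^2\prod_i\frac{e^{2tv(x_i)}\,dA(x_i)}{\max(1,\rho|x_i|)^{2M}}
\le\frac{\pi^n}{n!}\,\rho^{-M^2-2Mn}\,n^{-\sigma t}\,e^{2tn\bar v+C(t^2+M)} .
\]
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:tight}]
We will show that, for some $\eps_1>0$ and all integers $1\le K\le\eps_1n$,
\begin{equation}\label{eq:shell}
\MM_r(K-1<X\le K)\le Ce^{-cK^2}.
\end{equation}
Let $M$ and $m$ be as in Lemma~\ref{lem:repl}, and condition on $(\xi_k)_{k>m}$.

\emph{Step 1: the Gaussian weight.} Put $I=\int_{|z|>1}|F_m|^2d\gamma$. Monomials are orthogonal on $\D_\delta$, and $|F-F_m|\le1$ there. Hence Jensen's inequality and Lemma~\ref{lem:laplace} give
\[
\sum_{k\le m}|\xi_k|^2\ge\int_{\D_\delta}|F|^2d\gamma-1+I\ge\cN e^{-CK/n}|b_0|^2-1+I .
\]
We have $I=\sum_{k\le m}|\xi_k|^2\,\Pp({\rm Poisson}(r^2)\le k)$. The probability here is at least $c$ for $k\ge r^2$, and at least $e^{-r^2}a_k^2$ for every $k$. In view of \eqref{eq:ak}, it is always at least $ca_k^2\rho^{2(k-n)}$. So $I$ controls the mean of $\rho^{-2n}|F_m|^2$ over $|z|=\rho$.

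Write $\widetilde F=b_0\prod_{i=1}^m(1-zx_i)$, with $x_i\in E$. The geometric mean of $\rho^{-n}|\widetilde F|$ over $|z|=\rho$ equals
\[
\mathfrak m=\rho^{-n}|b_0|\prod_i\max(1,\rho|x_i|).
\]
By Lemma~\ref{lem:repl}, $\mathfrak m^2\le C(1+I)$, and therefore $e^{-I/2}\le(CM)^M\mathfrak m^{-2M}$.

\emph{Step 2: exponential moments.} For $v$ as above, put
\[
\mathcal L=\sigma\log|b_0|+\sum_iv(x_i)-n\bar v .
\]
We change variables from $F_m$ to $\widetilde F$, and then to $(b_0,x)$. The latter change has Jacobian $|b_0|^{2m}\prod_{i<j}|x_i-x_j|^2$, and is $m!$-to-one. After Step~1, the integral over $b_0$ is
\[
\int|b_0|^{2(n+\sigma t)}e^{-\cN e^{-CK/n}|b_0|^2}dA(b_0)\le n!\,n^{\sigma t}\,\cN^{-(n+1)}e^{C(t^2+K)} ,
\]
and the integral over $x$ is bounded by Lemma~\ref{lem:gram}. The Gaussian density has the prefactor $\prod_{k\le m}(\pi a_k^2)^{-1}$, which we estimate by \eqref{eq:ak}. The factorials and the powers of $n$ cancel, and so do the powers of $\rho$. We obtain
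\begin{equation}\label{eq:tilt}
\int_{\{X\le K\}}e^{2t\mathcal L+I/2}\,d\MM_r\le\exp\big(Ct^2+CM\log(M+1)+M^3/n\big).
\end{equation}
The same bound holds conditionally on $(\xi_k)_{k>m}$.

\emph{Step 3: conclusion.} For $K=1$, take $t=0$ to get \eqref{eq:shell}. For $K\ge2$, at least one $X_i$ exceeds $K-1$. In cases (1), (2) and (3), the variable $\mathcal L$ equals, respectively,
\[
\log|z^{-n}\widetilde F(z)|,\qquad
-\frac1{2\pi}\int_0^{2\pi}\log|R_1^{-n}\widetilde F(R_1e^{i\theta})|\,d\theta,\qquad
\log\Big|\frac{\widetilde F(z)}{b_0h(z)^n}\Big| .
\]
If $X_2>K-1$, then $\mathcal L\ge K-C$ in case (2). If $X_1$ or $X_3$ exceeds $K-1$, then the sub-mean value property gives $\int e^{2t\mathcal L}dA(z)\ge ce^{2t(K-C)}$, where $z$ ranges over the band in (1) or (3). Apply \eqref{eq:tilt} with $t=c_1K$, where $c_1$ is small. These three events then have $\MM_r$-measure at most
\[
\exp\big(-c_1K^2+CK\log(K+1)+CK^3/n\big),
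\]
which is of the required size if $\eps_1$ is small.

If $X_4>K-1$, then $|\xi_{n+j}|>je^{K-1}$ for some $j$. When $j\le M$, this forces $I\ge ce^{2K}$. When $j>M$, it is an event for $(\xi_k)_{k>m}$ of probability at most $C\exp(-ce^{2K})$. In both cases, \eqref{eq:tilt} with $t=0$ suffices. This proves \eqref{eq:shell}.

By Lemma~\ref{lem:crude} in Appendix~\ref{app:crude}, the event $X>\lfloor\eps_1n\rfloor$ carries a proportion $o(1)$ of the mass of $\MM_r$. Thus the total mass is bounded, and $X$ is tight. Finally, fix $K$ and repeat Step~2 with $t=0$, restricting $|f(0)|^2=\cN|b_0|^2$ to $\big||f(0)|^2/n-1\big|>n^{-1/4}$. The integral over $b_0$ gains a factor $o(1)$, by concentration of the Gamma law. The proof is complete.
\end{proof}

\section{Convergence to a Gaussian model on the forbidden region}\label{s:limit}

\subsection{A splitting adapted to the hole}
For $y\in W$ and $|\zeta|<R$, define
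\[
\sQ y(\zeta)=\frac1{2\pi i}\int_{|u|=R}y(u)\Big(\frac{\psi'(u)}{\psi(u)-\psi(\zeta)}-\frac{\psi'(u)}{\psi(u)}\Big)du .
\]
The kernel differs from that of $P_+$ by a function which is holomorphic near $\overline\D_{R_*}\times\overline\D_{R_*}$. Hence
\[
\sQ=P_+-\sG,\qquad \sG=P_+\sG P_-,
\]
where the matrix entries of the Grunsky operator $\sG$ are $O(R_*^{-|j|-|k|})$. In particular, $\sG$ is nuclear on $W$.

By the jump formula, $(I-\sQ)y=Y_-\circ\psi$ for a function $Y_-$ which is holomorphic outside $\psi(\overline\D_R)$, including at $\infty$, and is bounded by $C\|y\|$. For $y=Y_r\circ\psi$, this is the usual splitting, so that $\sQ y=Y_{r,+}\circ\psi$.

\begin{lem}\label{lem:inv}
Let $w=e^a$ with $a\in W_-$, and let $\sC_w=P_+w^{-1}\sG w$ act on $W_+$. Then $I-\sC_w=P_+w^{-1}\sQ w$ is invertible.
\end{lem}

\begin{proof}
The operators $P_+w$ and $P_+w^{-1}$ are mutually inverse on $W_+$, which gives the identity. As $\sC_w$ is compact, it suffices to prove injectivity. Suppose that $\sQ(w\tau)=0$. Then $w\tau=Y_-\circ\psi$, and we may also write $a=A_-\circ\psi+\sQ a$. The function $Y_-e^{-A_-}$ outside $\psi(\D_R)$ and the function $(\tau e^{\sQ a})\circ\varphi$ inside it glue to a bounded entire function. It vanishes at $0$, so $\tau=0$.
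\end{proof}

\begin{lem}\label{lem:weight}
Let $p$ be a polynomial whose coefficients agree with those of $f$ up to order $n$. Suppose that $\|\zeta^{-n}p\|\le K$, that $p=p(0)e^g$ on $\D_{3/4}$ with $|g|\le K$, and that $|p(0)|^2=n(1+o(1))$. Then $Y_{r,-}\circ\psi=(I-\sQ)\zeta^{-n}p$ and, uniformly for fixed $K$,
\[
\sum_{k\le n}|\xi_k|^2=|p(0)|^2+\cI(g)+\lambda_r\|Y_{r,-}\|_{\rm out}^2+o(1).
\]
\end{lem}

\begin{proof}
The first claim holds because $I-\sQ$ annihilates $W_+$. The sum equals $\int|F_n|^2d\gamma$, and we have
\[
\sqrt\cN F_n=z^nY_{r,-}=h^n\cdot\big(p-\zeta^n\sQ\zeta^{-n}p\big)\circ\varphi .
\]
On $\D_\delta$, the subtracted term is $O(2^{-n})$. By Lemma~\ref{lem:laplace}, this disk contributes $|p(0)|^2+\cI(g)+o(1)$. On $\psi(\D_R)\setminus\D_\delta$, we have $|F_n|\le CK(R|h|)^n$, so the contribution is exponentially small by \eqref{eq:strict}. Outside $\psi(\D_R)$, the function $Y_{r,-}$ is bounded and holomorphic. The measure $\cN^{-1}|z|^{2n}d\gamma$ is radial, has mass $\lambda_r$, and concentrates on $|z|=\sqrt e$. This gives the last term.
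\end{proof}

\subsection{The limit}
Fix $\lambda>0$. Let $g$ and $H$ be as in \eqref{eq:gH}, and let
\[
Y_+(z)=\lambda^{-1/2}\sum_{j\ge1}\xi_je^{-j/2}z^j
\]
be independent of them. Put $w=e^{g^\#}$. By Lemma~\ref{lem:inv}, there is a unique $\tau\in W_+$ with
\begin{equation}\label{eq:linear}
\sQ\big(w(H+\tau)\big)=Y_+\circ\psi .
\end{equation}
Define $Y_-$ by $Y_-\circ\psi=(I-\sQ)w(H+\tau)$. Then $Y=Y_-+Y_+$ is holomorphic on $\Omega_R=\D_{\sqrt e}\setminus\psi(\overline\D_R)$, and $Y\circ\psi=w(H+\tau)$. Set
\[
\cW=|\det(I-\sC_w)|^{-2}\exp\big(-\cI(g)-\|\tau\|_2^2-\lambda\|Y_-\|^2_{\rm out}\big).
\]

\begin{prop}\label{prop:limit}
Suppose that $\lambda_r\to\lambda$. Then $\E\cW<\infty$, and for every bounded continuous functional $\fF$ on ${\rm Hol}(\Omega_R)$,
\[
\int\fF(Y_r)\,d\MM_r\longrightarrow\E[\fF(Y)\cW].
\]
\end{prop}

\begin{proof}
\emph{Step 1: truncation.} Let $p$ be the Taylor polynomial of $f$ of degree $N$. Almost surely, $f$ has no zeros on $\T$. We may thus choose $N=N(r)\ge2n$ so large that the following holds outside an event of probability $\cZ_r/n$: we have $p\in\cP_N$ exactly when $\cH_r$ occurs, and in that case $\|\zeta^{-n}(f-p)\|\le1/n$ and $|p/f-1|\le1/n$ on $\overline\D$.

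Use the coordinates $(p_n,\tau)$ on $\cP_N$, and write $w=w_{p_n}$ and $H=H_{p_n}$. Let $S_K$ be the set of \emph{data} $(p_n,(\xi_k)_{k>n})$ for which
\begin{gather*}
|\log(p_n/p_n(0))|\le K\ \text{ on }\D_{R^{-1/2}},\qquad \|H\|\le K,\\
|Y_{r,+}|\le K\ \text{ on }\D_{R_4},\qquad \big||p_n(0)|^2/n-1\big|\le2n^{-1/4}.
\end{gather*}
On $\cE_K$, Lemma~\ref{lem:conseq}(i) bounds $\|\zeta^{-n}p\|$ and $\|w_p^{-1}\|$. Hence $\|\zeta^{-n}p/p^\#\|=O(n^{-1/2})$, and Lemma~\ref{lem:lin}(iv) bounds $\|\tau\|$. Parts (i) and (ii) of that lemma then show that the data belong to $S_{K'}$ and that $\|\tau\|\le K'$, where $K'$ depends only on $K$.

\emph{Step 2: replacing $\tau$ by $(\xi_k)_{n<k\le N}$.} Let $P^N$ retain the powers up to $N-n$. Since $\sQ$ is the identity on $W_+$, we have $P^N\sQ(\zeta^{-n}p)=P^N(Y_{r,+}\circ\psi)$. Insert $\zeta^{-n}p=w\bH(\tau)$ and apply $P_+w^{-1}$ to obtain the equivalent relation
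\begin{equation}\label{eq:nonlin}
\Xi(\tau):=P_+\bH(\tau)-P_+w^{-1}P^N\sG\,w\bH(\tau)=P_+w^{-1}P^N(Y_{r,+}\circ\psi).
\end{equation}
The right-hand side is obtained from $(\xi_k)_{n<k\le N}$ by a product of triangular maps, with total real Jacobian $\prod_{n<k\le N}\cN a_k^2$.

For data in $S_{K'}$, the function $w$ stays in a compact subset of $\exp W_-$, so $(I-\sC_w)^{-1}$ is uniformly bounded. Fix $K''\ge K'$ such that the solution of \eqref{eq:linear} has norm at most $K''/2$ for all such data. On the ball $\|\tau\|\le K''$ we have $\eta_n=O(n^{-1/2})$. By Lemma~\ref{lem:lin}(ii), the map $\Xi$ is then $o(1)$-close in $C^1$ to the affine map
\[
\tau\mapsto(I-\sC_w)\tau-P_+w^{-1}\sG wH .
\]
It follows that $\Xi$ is injective on the ball, and that \eqref{eq:nonlin} has exactly one solution there. This solution is within $o(1)$ of the solution of \eqref{eq:linear}. Furthermore,
\[
\det D\Xi=\det(P_+D\bH)\,\det\big(I-(P_+D\bH)^{-1}P_+w^{-1}P^N\sG\,w\,D\bH\big).
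\]
The first factor tends to $1$ by Lemma~\ref{lem:lin}(iii). In the second, the operator subtracted from $I$ is $o(1)$-close to $\sC_w$ in nuclear norm. So the real Jacobian of $\Xi$ is $|\det(I-\sC_w)|^2+o(1)$.

\emph{Step 3: passing to the limit.} Let $\mathcal A$ be the event that $p\in\cP_N$, that the data lie in $S_{K'}$, and that $\|\tau\|\le K''$. By Lemma~\ref{lem:schur} and Step~2,
\[
\cZ_r^{-1}\,\E[\fF(Y_r);\mathcal A]
=\E_{\rm ref}\Big[\fF(Y_r)\,|\det D\Xi|^{-1}e^{|p_n(0)|^2-\sum_{k\le n}|\xi_k|^2};\,S_{K'}\Big].
\]
On the right, $p_n$ has the reference law and the $\xi_k$ with $k>n$ are independent standard Gaussians. We have $|p(0)|^2=|p_n(0)|^2+\|\tau\|_2^2$. By Lemmas~\ref{lem:weight} and~\ref{lem:lin}, the weight in the last expectation is $\cW+o(1)$, with $\cW$ evaluated at the data. It is uniformly bounded on $S_{K'}$.

By Lemma~\ref{lem:ref} and \eqref{eq:ak}, the data converge in law to $(g,H,Y_+)$. So, for all but countably many $K'$, the expectation converges to that of $\fF(Y)\cW$ over the corresponding limiting set. These sets exhaust the probability space as $K'\to\infty$. Since $\mathcal A$ contains $\cE_K$ up to an event of probability $\cZ_r/n$, Proposition~\ref{prop:tight} and monotone convergence finish the proof.
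\end{proof}

\subsection{Removing the weight}\label{ss:gauge}
We now condition on $g$. Let $\mu_1$ on $\partial G$ and $\mu_2$ on $|z|=\sqrt e$ be the pull-backs of normalized arc length under $\chi$. We identify functions on $G$ and on $\D$ by means of $\psi$.

For $V$ harmonic near $\overline G$, let $V^\Omega$ be the harmonic function on $\Omega$ which equals $V$ on $\partial G$, is constant on the outer circle, and has zero flux. Put
\[
\cD_G(V)=\frac1{2\pi}\int_G|\nabla V|^2dA,\qquad \cD_\Omega(V)=\frac1{2\pi}\int_\Omega|\nabla V^\Omega|^2dA .
\]
By the Jacobi triple product,
\begin{equation}\label{eq:jacobi}
\vartheta(s):=e^{s^2/(2T)}\Theta(s/T)={\rm const}\cdot e^{-s/2}\prod_{j\le0}(1+e^{s+Tj})\prod_{j>0}(1+e^{-s-Tj}).
\end{equation}
We say that $\fF$ is a \emph{zero functional} if it is a bounded continuous function of $\sum_{Y(z)=0}\phi(z)$, for some $\phi\in C_c(\Omega_R)$. By Hurwitz's theorem, such a functional is continuous at every $Y\not\equiv0$.

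\begin{prop}\label{prop:gauge}
There are constants $C_*>0$ and $s_*\in\R$, a continuous real-linear form $\ell$ and a continuous quadratic form $\mathfrak q$ on $\{g\in{\rm Hol}(\D):g(0)=0\}$, none depending on $\lambda$, such that for every zero functional $\fF$,
\[
\E[\fF(Y)\cW\mid g]=\frac{C_*\,e^{\ell(g)-\mathfrak q(g)-\cI(g)}}{\sqrt\lambda\;\vartheta(s)}\,\E\,\fF(L_{s/T}\circ\chi),\qquad
s=\log\lambda+s_*+2\int\Re g\,d\mu_1 .
\]
For polynomials $g$, we have $\mathfrak q(g)=\cD_\Omega(\Re g)-\cD_G(\Re g)$.
\end{prop}

Since $\mu_1$ has a real-analytic density, $\int\Re g\,d\mu_1$ extends continuously from polynomials to ${\rm Hol}(\D)$. This is how $s$ is to be understood.

\begin{proof}
Assume first that $g$ is a polynomial. Put $a=g^\#+\frac12\log\lambda$, and let $V=\Re g+\frac12\log\lambda$, so that $V=\Re a$ on $\T$. In $L^2(\T)\oplus L^2(\sqrt e\,\T)$, consider the closed subspace
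\[
\mathbb H_a=\{(e^{-a}\,Y\circ\psi,\ Y):\ Y\in H^2(\Omega)\}.
\]
By Lemma~\ref{lem:inv}, it is the graph over the range of $P_0=P_-\oplus P_+$ of the operator
\[
\sK:(H,\sqrt\lambda\,Y_+)\mapsto(\tau,\sqrt\lambda\,Y_-)
\]
defined by \eqref{eq:linear}. This operator is of trace class, since the maps $H\mapsto H\in W$ and $Y_+\mapsto Y_+\circ\psi\in W$ are nuclear.

The vector $(H,\sqrt\lambda Y_+)$ is a standard Gaussian vector on the range of $P_0$, and $\cW$ weights it by $e^{-\|\sK\,\cdot\,\|^2}$. Therefore $\E[\cW\mid g]=e^{-\cI(g)}Z(a)$, where
\[
Z(a)=|\det(I-\sC_{e^a})|^{-2}\det(I+\sK^*\sK)^{-1}.
\]
Under the weighted law, $\sqrt\lambda\,Y$ is the Gaussian series built from an orthonormal basis of $\mathbb H_a$.

\emph{Step 1: the zeros.} Solve the Dirichlet problem on $\Omega$, adjusting the boundary values by a constant on one component so that the flux vanishes. This gives a function $u$, holomorphic near $\overline\Omega$, and a number $s$ with
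\begin{equation}\label{eq:gauge}
|e^{-u}|^2e^{-2V}d\omega=d\mu_1\ \text{ on }\partial G,\qquad
|e^{-u}|^2\frac{d\theta}{2\pi}=e^sd\mu_2\ \text{ on }|z|=\sqrt e .
\end{equation}
The means of $\Re u$ with respect to $\mu_1$ and $\mu_2$ coincide. Hence $s=s_*+2\int V\,d\mu_1$, where $s_*$ depends only on $G$. By \eqref{eq:gauge}, the functions $e^{-u}\chi^j(1+e^{s+Tj})^{-1/2}$, $j\in\Z$, form an orthonormal basis of $\mathbb H_a$. Thus the zeros of $Y$ have the same law as those of $L_{s/T}\circ\chi$.

\emph{Step 2: the derivative of $Z$.} Replace $a$ by $\eps a$, and let primes denote derivatives in $\eps$. Let $\Pi$ be the orthogonal projection onto $\mathbb H_{\eps a}$, and let $\sE$ be the projection onto it along $\ker P_0$. Write $\Pi_\T$ and $\sE_\T$ for their compressions to $L^2(\T)$.

We have $\mathbb H_{\eps a}=e^{\eps\mathsf m}\mathbb H_0$ with $\mathsf m=(-a)\oplus0$. In block form with respect to $P_0$, and with $\mathsf R=(I+\sK^*\sK)^{-1}$,
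\[
\sK'=\mathsf m_{10}+\mathsf m_{11}\sK-\sK\mathsf m_{00}-\sK\mathsf m_{01}\sK,\qquad
\Pi-\sE=\begin{pmatrix}\mathsf R-I&\mathsf R\sK^*\\ \sK\mathsf R-\sK&\sK\mathsf R\sK^*\end{pmatrix}.
\]
Comparing the two formulas, we get
\begin{equation}\label{eq:der1}
\big(\log\det(I+\sK^*\sK)\big)'=2\Re\tr(\mathsf R\sK^*\sK')=-2\Re\tr\big(a(\Pi_\T-\sE_\T)\big).
\end{equation}
Next, put $\sS=P_+e^{-\eps a}\sQ e^{\eps a}$. On $W_+$ we have $I-\sC=\sS P_+$, and \eqref{eq:linear} gives $\sE_\T-P_-=-(\sS P_+)^{-1}\sS P_-$. Since $P_+aP_-=0$,
\[
(\sS P_+)'=[\sS P_+,P_+aP_+]+\sS P_-aP_+ .
\]
The commutator does not contribute to $\tr((\sS P_+)^{-1}(\sS P_+)')$, because $\sS P_+-I$ is of trace class and commutes with $(\sS P_+)^{-1}$. Hence $(\log\det(I-\sC))'=-\tr(a(\sE_\T-P_-))$. On combining this with \eqref{eq:der1}, the terms containing $\sE_\T$ cancel, and
\begin{equation}\label{eq:der2}
\big(\log Z(\eps a)\big)'=2\tr\big(V(\Pi_\T-P_-)\big).
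\end{equation}

\emph{Step 3: the trace.} Let $u_\eps$ and $s_\eps$ be given by \eqref{eq:gauge} for $\eps V$. Write $\chi(\psi(e^{i\theta}))=e^{i\beta(\theta)}$ and $\Upsilon_\eps=-\Im(u_\eps\circ\psi+\eps a)$ on $\T$, and use dots for derivatives in $\theta$. By Step~1, the kernel of $\Pi_\T$ with respect to $d\theta/2\pi$ is
\[
e^{i(\Upsilon_\eps(\theta)-\Upsilon_\eps(\theta'))}\sqrt{\dot\beta(\theta)\dot\beta(\theta')}\;\sum_j\frac{e^{ij(\beta(\theta)-\beta(\theta'))}}{1+e^{s_\eps+Tj}} .
\]
Away from $x=0$, the kernel $\sum_{j\le0}e^{ijx}$ of $P_-$ equals $1/(ix)+\frac12+O(x)$. The singular parts therefore cancel, and $\Pi_\T-P_-$ has a smooth kernel. By \eqref{eq:jacobi}, its value on the diagonal is
\[
\dot\Upsilon_\eps+\frac{\dot\beta-1}2+\dot\beta\sum_j\Big(\frac1{1+e^{s_\eps+Tj}}-1_{j\le0}\Big)
=\dot\Upsilon_\eps-\frac12-\dot\beta\,\frac{\partial_s\vartheta}{\vartheta}(s_\eps).
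\]
Now $\Re(u_\eps-u_0)=-\eps V^\Omega$. By the Cauchy--Riemann equations, $\dot\Upsilon_\eps-\dot\Upsilon_0$ is $\eps$ times the sum of the radial derivatives of $V$ and of $V^\Omega\circ\psi$ on $\T$. Green's formula gives
\[
\int V(\dot\Upsilon_\eps-\dot\Upsilon_0)\,\frac{d\theta}{2\pi}=\eps\big(\cD_G(V)-\cD_\Omega(V)\big).
\]
Since $s_\eps'=2\int V\dot\beta\,d\theta/2\pi$, integrating \eqref{eq:der2} over $0\le\eps\le1$ yields
\[
\log\frac{Z(a)}{Z(0)}=\cD_G(V)-\cD_\Omega(V)+\ell(g)-\tfrac12\log\lambda-\log\frac{\vartheta(s)}{\vartheta(s_*)},
\]
where $\ell(g)=2\int\Re g\;\dot\Upsilon_0\,d\theta/2\pi$. This proves the proposition for polynomials.

The form $\ell$ extends continuously to ${\rm Hol}(\D)$, since $\Upsilon_0$ is real-analytic. By Lemma~\ref{lem:inv} and dominated convergence, $\E[\fF(Y)\cW\mid g]$ is continuous in $g\in{\rm Hol}(\D)$, and it is positive for $\fF=1$. The choice $\fF=1$ shows that $\mathfrak q$ extends continuously as well. The general case follows by density.
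\end{proof}

\section{Proofs of the main results}

\subsection{Averaging over the field in the hole}
With $V=\Re g$, the law of $g$ has the formal density $\exp(-\sum k|g_k|^2)=\exp(-2\cD_G(V))$. The form $\mathfrak q$ is continuous on ${\rm Hol}(\D)$, so its matrix decays exponentially, and $2\cD_G+\mathfrak q\ge\cD_G$. The weight $e^{\ell-\mathfrak q-\cI}$ is therefore integrable. After normalization, it turns the law of $g$ into a Gaussian law which does not depend on $\lambda$. The quadratic part of its formal energy is
\[
\mathcal B=\cD_G+\cD_\Omega+(\text{a non-negative form in }g_1).
\]

We compute the variance of $\int V\,d\mu_1$ under this law. The function $V_*=\log|h|$ vanishes to second order at $0$, and $V_*^\Omega=\log|z|-\log|\chi|$. The jump of the normal derivative across $\partial G$ is the same as that of the function equal to $-\log|\varphi|$ inside and $-\log|\chi|$ outside. Hence, by Green's formula,
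\[
\mathcal B(V,V_*)=\int V\,d(\mu_1-\omega)=\int V\,d\mu_1\qquad\text{whenever }V(0)=0 .
\]
The variance is thus $\frac12\mathcal B(V_*,V_*)=\frac12\int V_*\,d\mu_1$. Since $V_*^\Omega$ has zero flux, the last integral equals the value $(1-T)/2$ of $V_*^\Omega$ on the outer circle. This shows, incidentally, that $T\le1$, with equality only if $V_*=0$, that is, if $G=\D$.

It follows that $s$ is Gaussian with variance $1-T$ and mean $y=\log\lambda+s_G$, where $s_G$ depends only on $G$. For bounded measurable $\Psi$, completing the square gives
\[
\E\big[e^{-s^2/(2T)}\Psi(s/T)\big]=\sqrt T\,e^{-y^2/2}\,\E\,\Psi(x_y).
\]
The limit $Y$ is almost surely not identically zero, so Proposition~\ref{prop:limit} applies to zero functionals. Together with Proposition~\ref{prop:gauge} and \eqref{eq:jacobi}, it shows that, if $\lambda_r\to\lambda$, then
\begin{equation}\label{eq:final}
\frac{\E[\fF(Y_r);\cH_r]}{\cZ_r}\longrightarrow C_{**}\,\lambda^{-1/2}e^{-y^2/2}\,\cM(y)\int\E\,\fF(L_x\circ\chi)\,d\pi_y(x),
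\end{equation}
where $C_{**}>0$ is a constant.

\subsection{Proof of Theorem~\ref{thm:prob}}
Recall $d$ from \eqref{eq:d}. By Lemma~\ref{lem:laplace}, $\log\lambda_r=d-\fa+o(1)$. The classical formula
\[
\log\prod_{k<N}k!=\frac{N^2}2\log N-\frac34N^2+\frac N2\log2\pi-\frac1{12}\log N+{\rm const}+o(1),
\]
applied with $N=n+1$, gives
\[
\sum_{k\le n}\log a_k^2=S_r-\tfrac12\big(d+\tfrac12\big)^2+{\rm const}+o(1),
\]
where
\[
S_r=\frac{e^2}4r^4-\frac e2r^2\log(2\pi r^2)+\frac18\log^2(2\pi r^2)+\frac16\log r .
\]
Take $\fF=1$ in \eqref{eq:final}. The limit is continuous in $\lambda$, and $\lambda_r$ stays in a compact set, so we may substitute $\lambda_r$ for $\lambda$. Inserting the expansion of $\log\cN$ from Lemma~\ref{lem:laplace}, we obtain
\begin{multline}\label{eq:almost}
\log\Pp(\cH_r)=-S_r-\fa er^2+(\fa+\fb)\log r-(\fb+s_G)\,d\\
+\log\cM(d-\fa+s_G)+{\rm const}+o(1).
\end{multline}

So far, $n$ has been any integer exceeding $2r^2$ with $|\log a_n|\le2$. For large $r$ there are two consecutive such integers. Passing from one to the other increases $d$ by $1$, and changes neither $\Pp(\cH_r)$ nor the periodic term in \eqref{eq:almost}. Consequently $s_G=-\fb$, and
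\begin{equation}\label{eq:phase}
d-\fa+s_G\equiv y_r\pmod1 .
\end{equation}
Since $\Lambda_r=\log(2\pi r^2)-2\fa$, formula \eqref{eq:almost} is the asserted expansion. \qed

\subsection{Proof of Theorem~\ref{thm:out}}
Given $\phi\in C_c(\Omega)$, choose $R$ so close to $1$ that $\phi$ is supported in $\Omega_R$. Every subsequence has a further subsequence along which $\lambda_r$ converges, say to $\lambda$. By \eqref{eq:phase}, $\log\lambda+s_G$ is then congruent modulo $1$ to the limit of $y_r$. The functions $F$ and $Y_r$ have the same zeros in $\Omega$. Dividing \eqref{eq:final} by the same formula with $\fF=1$, we get
\[
\E[\fF(F)\mid\cH_r]\longrightarrow\int\E\,\fF(L_x\circ\chi)\,d\pi_y(x)
\]
for every zero functional $\fF$. The right-hand side depends only on $y$ modulo $1$, so the convergence holds along the whole sequence. \qed

\appendix

\section{Trial polynomials}\label{app:gram}

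\begin{proof}[Proof of Lemma~\ref{lem:gram}]
The integral is the Gram determinant of $1,x,\dots,x^{m-1}$ for the weight $\max(1,\rho|x|)^{-2M}e^{2tv}$ on $E$. By Hadamard's inequality, it is at most the product of the squared norms of any monic polynomials of degrees $0,\dots,m-1$.

The exterior conformal map of $E$ is $\phi_E(x)=1/\varphi(1/x)=x+O(1)$. In each of the three cases, the following properties hold uniformly in the parameters. The function $v$ is bounded above, and is real-analytic near $\partial E$ and near the circle $|x|=1/\rho$. Its mean over that circle is zero. Its mean with respect to the equilibrium measure of $E$ is $\bar v$, and $\frac1{2\pi}\int_{\partial E}\partial_nv\,|dx|=\sigma$. The value of $\bar v$ follows from the fact that $\int\log|1-z/u|\,d\omega(u)$ equals $\log|z|$ outside $G$ and $\log|h(z)|$ inside.

Put $L=\lceil C_1(t+1)\rceil$, where $C_1$ is large. For $t\le cn$ we have $L\le n$. Below, $\theta<1$ is a fixed number close to $1$.

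\emph{Degrees $j<M$.} The monomial $x^j$ has squared norm at most $Ce^{Ct}\rho^{-2j}$. We use it for the at most $2L$ indices with $\min(j,M-j)<L$.

For the other indices, let $\mathfrak v$ be holomorphic near $\{|x|\ge\theta^2/\rho\}$, with $\mathfrak v(\infty)=0$ and $\Re\mathfrak v=v$ on $|x|=1/\rho$. Take the polynomial part of $x^je^{-t\mathfrak v}$. By Cauchy's formula, it differs from $x^je^{-t\mathfrak v}$ by $O(e^{Ct}\theta^j\rho^{-j})$ on $\rho|x|\ge\theta$, and is itself of this size on $\rho|x|\le\theta$. On the former part of $E$, we have $v-\Re\mathfrak v\le C\big|\log(\rho|x|)\big|$. Hence
\[
\frac{|x^je^{-t\mathfrak v}|^2e^{2tv}}{\max(1,\rho|x|)^{2M}}
\le\rho^{-2j}\exp\Big(\big(Ct-2\min(j,M-j)\big)\big|\log(\rho|x|)\big|\Big)\le\rho^{-2j},
\]
and the squared norm is at most $C\rho^{-2j}$. Altogether, these degrees contribute at most $\rho^{-M^2}e^{C(t^2+M)}$.

\emph{Degrees $M+l$ with $0\le l<n$.} We use $x^MP_l$, where $P_l$ is monic of degree $l$. Its squared norm is at most $\rho^{-2M}\int_E|P_l|^2e^{2tv}dA$.

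Let $\mathfrak v$ now be holomorphic outside $E$, with $\mathfrak v(\infty)=0$ and $\Re\mathfrak v=v-\bar v$ on $\partial E$. Both $\mathfrak v$ and $\phi_E$ extend to $|\phi_E|\ge\theta^2$. For $l\ge L$, let $P_l$ be the polynomial part of $\phi_E^l\phi_E'e^{-t\mathfrak v}$. As before, it agrees with this function up to $O(e^{Ct}\theta^l)$ on the collar $\theta\le|\phi_E|\le1$, and is $O(e^{Ct}\theta^l)$ on the rest of $E$.

On the collar, write $\phi_E=e^{-s+i\alpha}$. Then $v-\bar v-\Re\mathfrak v=-s\,k(\alpha)+O(s^2)$, where $k$ is bounded and has mean $\sigma$. The collar contributes
\[
e^{2t\bar v}\iint e^{-2(l+1)s-2tsk(\alpha)+O(ts^2)}\,ds\,d\alpha
\]
to the main term. The error terms are exponentially small in $l$ when $C_1$ is large, and we obtain
\[
\int_E|P_l|^2e^{2tv}dA\le\frac{\pi e^{2t\bar v}}{l+1}\Big(1-\frac{\sigma t}{l+1}+\frac{C(t+1)^2}{l^2}\Big).
\]
For $l<L$, the polynomial part of $\phi_E^l\phi_E'$ gives the bound $Ce^{Ct}/(l+1)$. The product over all $l<n$ is therefore at most
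\[
\frac{\pi^n}{n!}\,e^{2tn\bar v}\,(n/L)^{-\sigma t}\,e^{C(t^2+1)} .
\]
Since $L^{t}\le e^{C(t^2+1)}$, the lemma follows.
\end{proof}

\section{The initial estimate}\label{app:crude}

\begin{lem}\label{lem:crude}
For every $\eps>0$, we have $\Pp(X>\eps n\mid\cH_r)\to0$.
\end{lem}

\begin{proof}
Since $G\subset\D_{\sqrt e}$, we have $\Pp(\cH_r)\ge e^{-Cr^4}$ by \cite{ST}. Fix $\eps'>0$, and let $A$ be large in terms of $\eps'$. With conditional probability tending to $1$,
\[
|\xi_k|\le r^3+k\ \text{ for all }k,\qquad \max_{k\le Ar^2}|\xi_k|\ge e^{-\eps'r^2},
\]
because these statements fail with probability at most $Ce^{-r^6}+e^{-2\eps'Ar^4}$. The first bound gives $X_4=O(\log r)$. It also shows that $U_r=r^{-2}\log|F|$ satisfies $U_r\le|z|^2/2+o(1)$ locally uniformly. The second bound, together with Cauchy's estimate on the circle $|z|=\sqrt k/r$, gives
\[
\sup_{|z|\le\sqrt A}\big(U_r-|z|^2/2\big)\ge-\eps'-o(1).
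\]

Let $U$ equal $e\log|h|$ on $G$, $e\log|z|$ on $\overline\Omega$, and $|z|^2/2$ for $|z|\ge\sqrt e$. Then $U\le|z|^2/2$, and the Riesz measure of $U$ is the limit in \eqref{eq:NW}. Consider any sequence of functions $F$ which are zero-free in $G$, satisfy the above bounds, and whose zeros converge as in \eqref{eq:NW}. The functions $U_r$ are precompact in $L^1_{\rm loc}$. Each limit differs from $U$ by a harmonic function which is bounded above, and hence by a constant. By Hartogs' lemma \cite[\S3.2]{Ho}, this constant lies in $[-\eps',0]$.

Since $\eps'$ is arbitrary, \eqref{eq:NW} implies that $U_r\to U$ in $L^1_{\rm loc}$ in conditional probability. Recall that $n/r^2\to e$. Hartogs' lemma gives $X_1\le o(n)$. Circular means of subharmonic functions are monotone in the radius, so they converge as well, and $X_2=o(n)$. Finally, the $U_r$ are harmonic on $G$, so they converge locally uniformly there, and $X_3=o(n)$.
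\end{proof}

\end{document}
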